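\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bR}{\mathbf R}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Sharp variation estimates for triple recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a jump inequality for trilinear averages on the line, with the optimal power $\lambda^{-2}$ of the jump size up to a factor $\lambda^{-\eps}$. As an application, we obtain pointwise $r$-variation estimates in the sharp range $r>2$ for Furstenberg's triple recurrence averages, on every invertible probability-preserving system.
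\end{abstract}

\maketitle

\section{Introduction}

We study the fluctuations in $t$ of the trilinear averages
\begin{equation}\label{e:A}
A_t(f_1,f_2,f_3)(x)=\frac1t\int_0^t f_1(x+a_1y)f_2(x+a_2y)f_3(x+a_3y)\,dy,
\end{equation}
where $a_1,a_2,a_3$ are fixed distinct nonzero real numbers. Our main result says that they have essentially no more jumps than a martingale. Its main application extends the sharp variation theorem of Becker and Durcik \cite{BD} from double recurrence to triple recurrence.

\subsection{Jumps of trilinear averages}
For a function $a$ on a set $\Theta\subset\R$, let
\[
\|a\|_{V^r(\Theta)}=\sup_{t_0<\dots<t_J}\Big(\sum_{j=1}^J|a(t_j)-a(t_{j-1})|^r\Big)^{1/r}.
\]
Let $N_\lambda(a)$ be the supremum of all $J$ for which there are $s_1<t_1\le\dots\le s_J<t_J$ in $\Theta$ with $|a(t_j)-a(s_j)|>\lambda$ for each $j$. We write $\cM$ for the uncentered Hardy--Littlewood maximal operator.

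\begin{theorem}\label{t:main}
Let $\eps>0$ and $r>2$. There exists $C>0$ such that the following holds. Let $B\ge1$, let $|f_i|\le B$, and put
\[
G=\{x\in[0,1):\cM(|f_i|^2)(x)\le1\text{ for }i=1,2,3\}.
\]
Then for all $\lambda>0$ and $\Lambda\ge1$,
\begin{equation}\label{e:jump}
\big|\{x\in G:N_\lambda(A_t(x):0<t\le1)\ge\Lambda\}\big|\le C\,\frac{(B\Lambda(1+\lambda^{-1}))^{\eps}}{\lambda^2\Lambda}.
\end{equation}
Moreover,
\begin{equation}\label{e:var}
\big\|\,\|A_t(x)\|_{V^r_t((0,1])}\big\|_{L^2_x(G)}\le CB^\eps.
\end{equation}
\end{theorem}

The principal case is $B=1$, where $G=[0,1)$. For two functions, variation estimates were proved by Do, Oberlin and Palsson \cite{DOP} for large $r$, and by Becker and Durcik \cite{BD} for all $r>2$. Both proofs rest on the time-frequency analysis of the bilinear Hilbert transform. That method does not apply to \eqref{e:A}, which has quadratic modulation symmetries.

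\subsection{Sharp variation estimates for ergodic averages}
Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$. For distinct nonzero integers $a_1,a_2,a_3$, consider
\[
M_N(f_1,f_2,f_3)(x)=\frac1N\sum_{n=0}^{N-1}f_1(T^{a_1n}x)f_2(T^{a_2n}x)f_3(T^{a_3n}x).
\]
These averages come from Furstenberg's proof \cite{Fu} of Szemer\'edi's theorem. Host and Kra \cite{HK} and Ziegler \cite{Zi} proved norm convergence for any number of functions. Bourgain \cite{B90} proved pointwise convergence for two functions. For three functions this was still recorded as open in \cite{BD}. It has since been obtained from an oscillation estimate in the preprint \cite{O1}; see \cite[Lemma 2.5]{O2} for the deduction in the case of positive slopes.

We determine the exponents $r$ for which this convergence holds with finite $r$-variation.

\begin{theorem}\label{t:ergodic}
Let $r>2$. There exists $C>0$, depending only on $r$ and the $a_i$, such that for every system $(X,\mu,T)$,
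\[
\big\|\,\|M_N(f_1,f_2,f_3)(x)\|_{V^r_N(\N)}\big\|_{L^2_x(X)}\le C\|f_1\|_\infty\|f_2\|_\infty\|f_3\|_\infty.
\]
If $f_1,f_2,f_3\in L^p(X)$ for some $p>2$, then the $r$-variation is finite almost everywhere.
\end{theorem}

Since $\lambda N_\lambda(a)^{1/r}\le\|a\|_{V^r}$, the same conclusions hold for $\sup_\lambda\lambda N_\lambda^{1/r}$. The restriction $r>2$ is necessary already for $f_2=f_3=1$, see \cite[Section 1.2]{BD}. We do not know of an earlier pointwise variation estimate in this range. For the weaker norm variation, the range in the literature is $r>4$. It is due to Durcik, Slav\'ikov\'a and Thiele \cite{DST}, who treat three commuting transformations; see also \cite{vD}.

We do not obtain the jump inequality with $\eps=0$, and we do not treat four functions or general commuting transformations.

\subsection{The method}
The proof does not use \cite{O1,O2}, time-frequency estimates, or an inverse theorem for the $U^3$ norm. It has two parts. The first shows that, up to an error $K^{-c}$, the averages move only at $K$ scales selected by a stopping time. The second bounds the $2$-variation on those scales by $K^\eps$.

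Both parts replace all three functions by combinations of what we call atoms. The average of three atoms can be written in terms of a linear average in auxiliary variables. Consequently it changes only at a few scales, and these do not depend on $x$.

Several ideas are taken from earlier work. Decompositions into dual functions and uniform errors follow Gowers \cite{Go} and Walsh \cite{Wa}, and Tao \cite{Ta} applied regularity across scales to multilinear singular integrals. The repeated reduction of a family of scales is modeled on Alves and Grafakos \cite[Section 4]{AG}. The counting of tiles in Section \ref{s:atoms} is Fefferman's \cite{Fe}. Lemma \ref{l:chang} is a multiscale form of Chang's lemma \cite{Ch}, with an entropy proof in the style of Lee \cite{Lee}. Lemma \ref{l:oneatom} adapts the Gaussian telescoping of Durcik, Kova\v c, \v Skreb and Thiele \cite{DKST}.

\subsection{Notation}
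The constants $c,C$, and those implicit in $\lesssim$, depend only on the $a_i$ unless indicated otherwise. They may change from line to line. We write $e(z)=e^{2\pi iz}$ and $\av{g}_Q=|Q|^{-1}\int_Qg$. Put
\[
C_0=2+2\max|a_i|,\qquad I(x,t)=[x-C_0t,x+C_0t].
\]
We use the norm $\|a\|_{\cV(\Theta)}=\sup_\Theta|a|+\|a\|_{V^2(\Theta)}$. If $\Theta$ is split into consecutive pieces $\Theta_b$, then
\begin{equation}\label{e:pieces}
\|a\|_{\cV(\Theta)}^2\lesssim\sum_b\|a\|_{\cV(\Theta_b)}^2 .
\end{equation}

We fix a small power of two $t_*$ and consider only $t\ge t_*$. No estimate depends on $t_*$. Families of dyadic intervals are finite. The \emph{height} of a family is the largest number of its members that have a common point.

A family is $\Lambda$-\emph{Carleson} if its members inside any dyadic $P$ have total length at most $\Lambda|P|$. By the John--Nirenberg lemma, the points of $P$ lying in more than $C\Lambda k$ of these members then have measure at most $2^{-k}|P|$.

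\section{Outline of the proof of the jump inequality}

In this section we state the two main propositions and the lemmas common to their proofs. We then deduce Theorem \ref{t:main}.

\subsection{Reduction to few scales}
For a family $\cA$ of dyadic subintervals of $[0,1)$ let
\[
\cT_\cA(x)=\bigcup_{x\in I\in\cA}[|I|/2,|I|].
\]
The components of $[t_*,1]\setminus\cT_\cA(x)$ are the \emph{gaps} of $\cA$ at $x$.

\begin{proposition}\label{p:few}
Let $|f_i|\le1$ and $K\ge2$. There are a family $\cA$ of height at most $K$ and a set $E$ with $|E|\lesssim K^{-c}$ such that, for $x\in[0,1)\setminus E$, the oscillation of $t\mapsto A_t(x)$ on each gap is $O(K^{-c})$.
\end{proposition}

\subsection{Variation on few scales}
A \emph{scheme} on a dyadic interval $J$ consists of a family $\cQ$ of dyadic subintervals, a power of two $M$, and a positive integer $n$. Its times are taken from the net
\[
\Theta_n=\{2^k(1+l/n):k\in\Z,\ 0\le l<n\}.
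\]
A pair $(x,t)$ with $t\in\Theta_n$ \emph{belongs} to $Q\in\cQ$ if $|Q|/(2M)<t\le|Q|/M$ and $I(x,t)\subset Q$. Let
\[
m_tg(x)=\sup_{s\ge t}\av{|g|^2}_{I(x,s)}^{1/2}.
\]
The pair is \emph{active} if it belongs to some $Q\in\cQ$ and $m_tf_i(x)\le1$ for all $i$. Let $V(x)$ be the $\cV$ norm of $A_t(f_1,f_2,f_3)(x)$ over the times $t$ with $(x,t)$ active.

For $\Gamma\ge2$, let $\bR(K,\Gamma)\ge1$ be the least constant such that
\[
\int_J\min(V^2,\Gamma)\le\bR(K,\Gamma)|J|
\]
whenever $\cQ$ has height at most $K$ and $M,n,\|f_i\|_\infty\le\Gamma$.

\begin{proposition}\label{p:var}
For every $\eps>0$ we have $\bR(\Gamma,\Gamma)\lesssim_\eps\Gamma^\eps$.
\end{proposition}

A single range of scales is easy to estimate. If $I$ contains a point $x_0$ with $m_{|I|}f_i(x_0)\le1$ for all $i$, then
\begin{equation}\label{e:trivial}
\int_I\|A_t(x)\|_{\cV([|I|/2,|I|])}^2\,dx\lesssim\int_IA_{|I|}(|f_1|,|f_2|,|f_3|)^2\lesssim|I|.
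\end{equation}
For the last step, dualize and apply the Cauchy--Schwarz inequality to two pairs of functions.

\subsection{Atoms}
An \emph{atom} for an interval $Q$ is a function
\[
D(z)=\int c(h)\,w(z+h)\,e(\theta(h)z)\,dh,
\]
where $\theta$ is real and measurable, and $c$ is supported in an interval $H$ with $|H|\ge|Q|$. We use three normalizations:
\begin{align*}
\cD_R&:\quad \|c\|_1\le1,\quad |c|\le R/|H|,\quad |w|\le1,\\
\cD^\infty&:\quad |c|\le1/|H|,\quad \|w\|_2^2\le|H|,\\
\cD^2&:\quad \|c\|_2^2\le1/|H|,\quad\|w\|_2^2\le|H|.
\end{align*}
All atoms are bounded by one. For a given class, $\|\cdot\|_Q$ is the gauge of the closed convex hull of the atoms in $L^2(Q)$. Then $\|S\|_P\le\|S\|_Q$ for $P\subset Q$.

We call $U$ $\delta$-\emph{uniform} on $Q$ if $|\av{U\overline D}_Q|\le\delta$ for all atoms $D$. Choosing $\theta(h)$ and the argument of $c(h)$ separately for each $h$ gives
\begin{equation}\label{e:uniform}
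\int|c(h)|\sup_{\theta\in\R}\big|\av{U\,w(\cdot+h)\,e(\theta\,\cdot)}_Q\big|\,dh\le\delta
\end{equation}
for all $c,w$ allowed in the class.

Given a clipping level $T\in[1,\infty]$, let $\psi$ be the convex function on $\mathbb C$ with $\psi(0)=0$ and gradient $\psi'(z)=z\min(1,T/|z|)$.

\begin{lemma}\label{l:reg}
Fix a class of atoms, $\delta>0$ and a bounded function $f$. For each dyadic $Q$, the expression $\av{\psi(f-S)}_Q+\delta\|S\|_Q$ attains a minimum $\Phi(Q)\le\frac12\av{|f|^2}_Q$ at some $S_Q$. The function $U_Q=\psi'(f-S_Q)$ is $\delta$-uniform on $Q$. For $P\subset Q$,
\[
\tfrac12\av{|U_Q-U_P|^2}_P\le\Delta(Q,P):=\av{\psi(f-S_Q)}_P+\delta\|S_Q\|_Q-\Phi(P).
\]
\end{lemma}

In particular $\|S_Q\|_\infty\le\|S_Q\|_Q\le\Phi(Q)/\delta$. If $P$ runs through a partition of $Q$, then
\begin{equation}\label{e:energy}
\sum_P|P|\Delta(Q,P)=|Q|\Phi(Q)-\sum_P|P|\Phi(P).
\end{equation}
For $T=\infty$ we have $f=S_Q+U_Q$ on $Q$ and $\av{|U_Q|^2}_Q\le\av{|f|^2}_Q$.

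\begin{lemma}\label{l:atoms}
Let $0<\eps,\eta<1/2$ and $R\ge2$. Let $\|S_i\|_J\le1$ for $i=1,2,3$, all with respect to $\cD_R$ or all with respect to $\cD^\infty$. There are a set $\Sigma$ of at most $(\eps^{-1}\log(R/\eta))^C$ powers of two and a set $E$ with $|E|\le\eta|J|$ such that
\[
|A_s(S_1,S_2,S_3)(x)-A_t(S_1,S_2,S_3)(x)|\le\eps
\]
whenever $x\notin E$, $t_*\le s<t$, $I(x,t)\subset J$, and $(s,t)$ meets no interval $(\sigma/2,\sigma)$ with $\sigma\in\Sigma$.
\end{lemma}

The essential points are that $\Sigma$ does not depend on $x$, and that its size is only polylogarithmic in $R$.

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume $\lambda\le2B^3$. By monotone convergence we may restrict to $t\ge t_*$. Let $K$ be a large fixed power of $2B\Lambda(1+\lambda^{-1})$. Apply Proposition \ref{p:few} to the functions $f_i/B$, and add $[0,1)$ to $\cA$. Exceptional sets of measure $O(K^{-c})$ are acceptable in \eqref{e:jump}.

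Take $n=\lceil100B^3/\lambda\rceil$. For $x\notin E$, moving $t$ up to the next point of $\Theta_n\cap\cT_\cA(x)$ changes $A_t(x)$ by at most $\lambda/4$. Hence
\begin{equation}\label{e:Nl}
N_\lambda\le4\lambda^{-2}\|A_t(x)\|_{\cV(\Theta_n\cap\cT_\cA(x))}^2.
\end{equation}

Let $M\approx K^2$ be a power of two. By \eqref{e:pieces} and \eqref{e:trivial}, the times $t\ge1/M$ contribute $O(\log K)$ to the integral over $G$ of the squared norm.

For the other times, translate the dyadic grid at random. For $I\in\cA$ with $|I|\le1/M$, the dilate $(2C_0+1)I$ fails to lie in one grid interval of length $M|I|/2$ with probability $O(1/M)$. Fix a translation for which the failing intervals have total length $O(1/K)$, and discard them.

Let $\cQ$ consist of the grid intervals of lengths $M|I|/2$ and $M|I|$ containing the remaining $I$. Their total length is $O(KM)$. So, after discarding another set of measure $O(1/K)$, we may assume that $\cQ$ has height at most $K^2M$. For the remaining $x\in G$, all times $t<1/M$ in \eqref{e:Nl} are active. Proposition \ref{p:var}, with $\Gamma=K^C\ge\lambda^2\Lambda$, and Chebyshev's inequality now give \eqref{e:jump}.

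For \eqref{e:var}, use $\|a\|_{V^r}^2\lesssim_r\sum_\lambda\lambda^2N_\lambda(a)^{2/r}$, where $\lambda\le2B^3$ runs through powers of two. Take $\eps$ small in terms of $r$. By \eqref{e:jump}, the integral of $N_\lambda^{2/r}$ over $G$ is $O((B^\eps\lambda^{-2-\eps})^{2/(r-r\eps)})$ for $\lambda\le1$, and $O(B^\eps\lambda^{-2})$ for $\lambda\ge1$. Since $r>2$, the sum is $O(B^{C\eps})$.
\end{proof}

\section{Proofs of the lemmas on atoms}\label{s:atoms}

\subsection{Regularization}

\begin{proof}[Proof of Lemma \ref{l:reg}]
A minimizer exists by weak compactness, and $S=0$ gives the bound for $\Phi$. Minimality on $P$ implies
\[
\operatorname{Re}\av{U_P\overline{(S-S_P)}}_P\le\delta(\|S\|_P-\|S_P\|_P)
\]
for all $S$. Taking $S=S_P+D$ shows uniformity. Since $\psi$ is convex and $\psi'$ is $1$-Lipschitz,
\[
\psi(b)\ge\psi(a)+\operatorname{Re}\big(\psi'(a)\overline{(b-a)}\big)+\tfrac12|\psi'(a)-\psi'(b)|^2.
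\]
Average this over $P$ with $a=f-S_P$ and $b=f-S_Q$, and use the previous inequality with $S=S_Q$.
\end{proof}

\subsection{Averages of three atoms}

\begin{proof}[Proof of Lemma \ref{l:atoms}]
Atoms are bounded and $s\ge t_*$. So by approximation in $L^2(J)$ we may assume that each $S_i$ is a finite convex combination of atoms. The substitution $h=m-a_iy$ gives
\begin{equation}\label{e:shift}
D(x+a_iy)=\int w(x+m)\,c(m-a_iy)\,e\big(\theta(m-a_iy)(x+a_iy)\big)\,dm .
\end{equation}
The factor $w$ no longer depends on $y$.

Multiply three such identities, and give $(m_1,m_2,m_3)$ the measure $dm/\prod|H_i|$. Take the disjoint union over all triples of atoms, with their convex weights. Foliating by lines in the direction $-(a_1,a_2,a_3)$, we obtain a measure space $Z\times\R$ on which
\begin{gather*}
A_t(x)=\iint W(z,u,x)\,G_t(z,u,x)\,dz\,du,\\
G_t=\frac1t\int_u^{u+t}c(z,v)\,e\big(\alpha(z,v)x+\beta(z,v)(v-u)\big)\,dv.
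\end{gather*}
Here $W=\prod w_i(x+m_i)$, $c=\prod|H_i|c_i$, $\alpha=\sum\theta_i$ and $\beta=\sum a_i\theta_i$. Thus $\|c\|_1\le1$ and $|c|\le R^3$. The functions $G_t$, $t\le|J|$, vanish outside a set of measure $O(1)$.

For $\cD_R$ we have $|W|\le1$. For $\cD^\infty$ we have $\|W\|_2\le1$ and $|G_t|\le1$. After replacing $\eps$ by a power of two near $c\eps^2$, it suffices in both cases to prove $\|G_s-G_t\|_1\lesssim\eps$. In this proof a scale is a power of two in $[\eps t_*/4,|J|]$.

\textbf{Tiles.} Suppose that for each scale $s$ we have a partition of $Z\times\R$ into cells, which becomes coarser as $s$ decreases. A tile of scale $s$ is a pair $(I,\omega)$, where $I$ is a dyadic segment of length $s$ on a line $\{z\}\times\R$ and $\omega$ is a cell. Call it \emph{heavy} if $\int_{I\cap\omega}|c|\,dv\ge\rho s$. Say that $(I',\omega')$ lies below $(I,\omega)$ if $I'\subset I$ and $\omega'\supset\omega$. Call a tile \emph{marked} if it lies below a heavy one.

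For maximal heavy tiles the sets $I\cap\omega$ are disjoint. Hence at each scale the segments of the marked tiles have total measure at most $1/\rho$, counted with multiplicity.

Let $\cH_s$ be the union of the sets $I\cap\omega$ over marked tiles of scale $s$. It grows as $s$ decreases. So the scales split into $O(1/\eps)$ blocks $[S,T]$ with
\[
\|c\one_{\cH_S\setminus\cH_T}\|_1\le\eps.
\]
Points outside $\cH_S$ lie in no heavy tile of scale at least $S$.

\textbf{Step 1: removing $\beta$.} Let the cells of scale $s$ be the preimages under $\beta$ of dyadic intervals of length $\eps/s$. Take $\rho=\eps^5R^{-3}$. Fix a block and $t\in[S,T]$.

Let $G'_t$ be the contribution of $c'=c\one_{\cH_S^c}$. Expanding the square and integrating in $u$ gives, for any $L\ge1$,
\begin{align}
\|G_t'\|_2^2&\lesssim\iint|c'(z,v)|\,\frac1t\int_{|v'-v|\le t}\frac{|c'(z,v')|\,dv'}{1+t|\beta(z,v)-\beta(z,v')|}\,dv\,dz\notag\\
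&\lesssim L\rho/\eps+R^3/L.\label{e:light}
\end{align}
Indeed, the $v'$ with $t|\beta(z,v)-\beta(z,v')|\le L$ lie in $O(L/\eps)$ tiles of scale about $t$. With $L=R^3\eps^{-2}$ we get $\|G_t'\|_1\lesssim\eps$.

On $\cH_T$, replace $\beta$ by the center $\beta_\omega$ of its cell of scale $T$. This costs $O(\eps)$. Put $g(z,\omega,v)=c\one_{\omega\cap\cH_T}e(\beta_\omega v)$, and regard $\omega$ as a new variable with counting measure. Let $K_t$ denote averaging over $[u,u+t]$. Then for $s,t\in[S,T]$,
\[
\|G_s-G_t\|_1\lesssim\eps+\|(K_s-K_t)(g\,e(\alpha x))\|_1.
\]
Here $\|g\|_1\le1$ and $|g|\le R^3$, and $g$ is supported on segments of length $T$ with total measure at most $1/\rho$.

\textbf{Step 2: removing $\alpha$.} Repeat the tile construction for $g$ on the scales in $[S,T]$, with a threshold $\rho'$. At every scale let the cells be the preimages under $\alpha$ of dyadic intervals of length $\eps/|J|$. Fix one of the resulting blocks $[S',T']$.

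Let $E_s$ denote averaging over dyadic segments of length $s$. For all $h$,
\begin{equation}\label{e:KE}
\|K_t(h-E_sh)\|_1\lesssim\frac st\|h\|_1,\qquad\|K_tE_sh-E_sh\|_1\lesssim\frac ts\|h\|_1.
\end{equation}
So for $t\ge S'/\eps$, the part $g'=g\one_{\cH_{S'}^c}$ contributes at most $C\eps+\|E_{S'}(g'e(\alpha x))\|_1$. As in \eqref{e:light}, but integrating in $x$,
\[
\frac1{|J|}\int_J\|E_{S'}(g'e(\alpha x))\|_1^2\,dx\lesssim\rho^{-1}\big(L\rho'/\eps+R^3/L\big).
\]
Take $\rho'=(\eps\eta/R)^C$ and $L=\rho'^{-1/2}$. Outside a set $E$ with $|E|\le\eta|J|$, the contribution of $g'$ is then $O(\eps)$ for all $O(\eps^{-2})$ blocks at once.

Fix $x_0\in J$. On $\cH_{T'}$, replace $e(\alpha x)$ by $e(\alpha x_0)e(\alpha_{\omega'}(x-x_0))$, where $\alpha_{\omega'}$ is the center of the cell $\omega'$. This costs $O(\eps)$. Treating $\omega'$ as another variable, we are left with $\|(K_s-K_t)g''\|_1$, where
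\[
g''=g\,e(\alpha x_0)\one_{\omega'\cap\cH_{T'}}
\]
does not depend on $x$.

\textbf{Step 3: a martingale.} We have $\|g''\|_1\le1$ and $|g''|\le R^3$. The functions $E_sg''$, $s\le T'$, are supported in a set of measure at most $1/\rho'$. Let $p=1+1/\log(R/\rho')$. H\"older's, Minkowski's and Burkholder's inequalities give, for any decreasing scales $s_j\le T'$,
\[
\sum_j\|(E_{s_j}-E_{s_{j+1}})g''\|_1^2\lesssim(p-1)^{-2}\|g''\|_p^2\lesssim\log^2(R/\rho').
\]
Thus $[S',T']$ splits into $O(\eps^{-2}\log^2(R/\rho'))$ blocks $[S'',T'']$ with $\|(E_{S''}-E_{T''})g''\|_1\le\eps$. By \eqref{e:KE}, we have $\|K_tg''-E_{T''}g''\|_1\lesssim\eps$ for $S''/\eps\le t\le\eps T''$.

Let $\Sigma$ consist of the powers of two within a factor $4/\eps$ of an endpoint of one of these blocks. It has the required size, and the lemma follows.
\end{proof}

\section{Reduction to few scales}

In this section we prove Proposition \ref{p:few}. All atoms are of class $\cD_R$. We treat $k=2$ and $k=3$ functions together, where $k=2$ means $f_3=1$.

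\subsection{The reduction step}

\begin{proposition}\label{p:step}
Let $|f_i|\le1$, let $\cA$ have height at most $K\ge2$, and let $0<\eps,\eta<1/2$. If $k=3$, assume $\eta=\eps$. There are a family $\cA'$ of height at most $(\eps^{-1}\log(K/\eta))^C$ and a set $E$ with $|E|\le\eta$ such that
\[
|A_s(x)-A_t(x)|\le\eps
\]
whenever $x\notin E$ and $s,t\in\cT_\cA(x)$ lie in the same gap of $\cA'$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:few}]
Let $d(K)$ be the infimum of the numbers that bound both $|E|$ and the oscillation, for some family of height at most $K$. Then $d(K)=0$ once $K$ exceeds the number of scales above $t_*$.

Apply Proposition \ref{p:step} with $\eps=K^{-c}$ to a nearly optimal family $\cA$ of height at most $K^2$. For small $c$ and large $K$, the family $\cA'$ has height at most $K$. Given $s<t$ in a gap of $\cA'$, pass from $s$ to $t$ through the first and last points of $[s,t]\cap\cT_\cA(x)$, if there are any. This gives $d(K)\le2d(K^2)+K^{-c}$. Hence
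\[
d(K)\le\sum_{j\ge0}2^jK^{-c2^j}\lesssim K^{-c}.\qedhere
\]
\end{proof}

Proposition \ref{p:step} rests on the next two lemmas.

\begin{lemma}\label{l:trees}
Let $|f|\le1$, $R\ge2$ and $0<\eps,\delta,\gamma,\eta<1/2$. There are a family $\cB$ of height $O(\eps^{-2}\gamma^{-1}\log(1/\eta))$, a set $E$ with $|E|\le\eta$, and $O(\eps^{-2}\log(1/\eta))$ generations $g$ with the following properties.

Generation $g$ consists of disjoint dyadic \emph{tops}, each partitioned into dyadic \emph{leaves}, and of functions $S^g,U^g$ supported on the tops. On each top $Q$ we have $\|S^g\|_Q\le1/\delta$. The function $U^g$ is bounded by $2/\eps$ and is $\delta$-uniform on each leaf.

For $x\notin E$ and each gap of $\cB$ at $x$, there are $g$ and a top $Q$ of generation $g$ such that, for all $t$ in the gap, $I(x,t)\subset Q$, the leaves of $Q$ meeting $I(x,t)$ have length at most $\gamma t$, and
\[
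\av{|f-S^g-U^g|}_{I(x,t)}\lesssim\eps.
\]
\end{lemma}

\begin{lemma}\label{l:inverse}
Let $\cA$ have height at most $K\ge2$, let $0<\eps,\eta<1/2$, and let $|U|,|f_2|,|f_3|\le1$. Suppose that $U$ is supported on disjoint dyadic leaves and is $\delta$-uniform on each. Call $(x,t)$ \emph{admissible} if $t\in\cT_\cA(x)$ and all leaves meeting $I(x,t)$ have length at most $\gamma t$. Let $A^*(x)$ be the supremum of $|A_t(U,f_2,f_3)(x)|$ over admissible pairs.
\begin{enumerate}
\item[(a)] If $f_3=1$, $\delta,\gamma\le c\eps$ and $R\ge CK/(\eps\eta)$, then $|\{A^*>\eps\}|\le\eta$.
\item[(b)] Put $\ell=\eps^{-1}\log K$. If $\delta,\gamma\le\ell^{-C}$ and $R\ge\exp(\ell^C)$, then $\int A^*\lesssim\eps$.
\end{enumerate}
The same holds with $U$ in another position.
\end{lemma}

Part (a) gives Proposition \ref{p:step} for $k=2$. That case is used to prove part (b), which then gives the case $k=3$.

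\begin{proof}[Proof of Proposition \ref{p:step}]
Apply Lemma \ref{l:trees} to $f_1,\dots,f_k$ in turn, with parameters $\eps_i,\delta_i,\gamma_i,R_i$ and with $\eta/10$. Take $\eps_i=c\eps\prod_{j<i}\delta_j$. This fixes a bound $G_i$ for the number of generations.

Next use Lemma \ref{l:inverse} to choose $\delta_i,\gamma_i,R_i$. We require, for each choice of $g_1,\dots,g_i$, that
\[
|A_t(S_1^{g_1},\dots,S_{i-1}^{g_{i-1}},U_i^{g_i},f_{i+1},\dots)(x)|\le c\eps
\]
at all admissible pairs, outside a set of $x$ of measure $c\eta/(G_1\cdots G_i)$. This is possible with $1/\delta_i$, $1/\gamma_i$ and $\log R_i$ at most $(\eps^{-1}\log(K/\eta))^C$.

On a gap of the union of the families $\cB_i$, the generations and tops are constant. For $t\in\cT_\cA(x)$ in such a gap, we may therefore replace each $f_i$ by $S_i^{g_i}$, with total error at most $\eps/4$.

For each choice of generations, the nonempty intersections $J$ of $k$ tops are disjoint dyadic intervals. Apply Lemma \ref{l:atoms} on each $J$ to the functions $\delta_iS_i^{g_i}$, with precision $c\eps\prod\delta_i$ and exceptional proportion $c\eta/\prod G_i$. For $k=2$, note that the constant $1$ is an atom. Let $\cA'$ consist of the $\cB_i$ and of all dyadic subintervals of each $J$ with length in the corresponding $\Sigma$.
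\end{proof}

\subsection{Trees}

\begin{proof}[Proof of Lemma \ref{l:trees}]
Use Lemma \ref{l:reg} with $T=2/\eps$, and put $e_Q=f-S_Q-U_Q$. Since $T|e_Q|\le\psi(f-S_Q)$, we have $\av{|e_Q|}_Q\le\eps/4$.

Given a top $Q$, call $P\subset Q$ good if $\Delta(Q,P)\le\eps^2$ and $\av{|e_Q|}_P\le\eps$. Starting from $Q$, bisect an interval as long as it is longer than $\gamma t_*$ and both children are good. The resulting intervals are the leaves of $Q$. The children of the leaves longer than $\gamma t_*$ are tops of the next generation. The first top is $[0,1)$.

Put $S^g=S_Q$ on $Q$ and $U^g=U_L$ on each leaf $L$. Leaves are good, so $\av{|f-S^g-U^g|}_L\le3\eps$.

The leaves with a child violating the second condition have total length at most $|Q|/2$. Those with a child violating the first are controlled by \eqref{e:energy}, which telescopes over the generations. So the total length $Y$ of the tops inside a top $Q$ satisfies
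\[
Y\le|Q|+\eps^{-2}|Q|+Y/2.
\]
Thus the tops are $O(\eps^{-2})$-Carleson.

Call $(x,t)$ irregular if $I(x,t)$ contains an endpoint of a top of length at least $\gamma t/2$. Let $\cB$ consist of the dyadic $I$ with $|I|\ge t_*$ for which $I\times[|I|/2,|I|]$ contains an irregular pair. This family is $O(\eps^{-2}\gamma^{-1})$-Carleson. Indeed, inside a dyadic $P$, each nearby top $Q$ with $|Q|\le|P|$ accounts for length $O(|Q|/\gamma)$, and the longer tops have only $O(1)$ endpoints near $P$. By the John--Nirenberg lemma, both the number of generations and the height of $\cB$ can be truncated as claimed, outside a set of measure $\eta$.

If $(x,t)$ is regular, let $Q$ be the smallest top containing $x$ with $|Q|\ge\gamma t/2$. Then $I(x,t)\subset Q$. A leaf longer than $\gamma t$ that meets $I(x,t)$ would have a child containing $I(x,t)$, contrary to minimality. Finally, $Q$ can change with $t$ only at an irregular pair.
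\end{proof}

\subsection{Uniform functions in bilinear averages}

\begin{proof}[Proof of Lemma \ref{l:inverse}(a)]
Fix $I\in\cA$ and a point $t$ of a $c\eps|I|$-net in $[|I|/2,|I|]$. Let $W$ be the set of $x\in I$ that have an admissible time in this range and satisfy $|A_t(x)|>\eps/2$. It suffices to show $|W|<c\eps\eta|I|/K$, so suppose otherwise.

Choose $b$ with $|b|=\one_W$ and $\int bA_t\ge\eps|W|/2$. Put $z=x+a_1y$, so that $x+a_2y=\kappa(z+\kappa'x)$ with $\kappa,\kappa'\ne0$. The leaves containing an endpoint of $x+a_1[0,t]$ contribute $O(\gamma|W|)$. On any other relevant leaf $L$, the function $U(z)$ is integrated against
\[
\frac1{|a_1|t}\int b(x)\one_{\{L\subset x+a_1[0,t]\}}f_2(\kappa(z+\kappa'x))\,dx.
\]
Since $|I|/|W|\le R$, this is $|W|/(|a_1|t)$ times an atom with $\theta=0$. Hence $\eps|W|\lesssim(\gamma+\delta)|W|$, a contradiction.
\end{proof}

\subsection{Uniform functions in trilinear averages}
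We need to control the large spectrum of a sparse set at all scales simultaneously.

\begin{lemma}\label{l:chang}
Let $W$ be a subset of positive measure of a dyadic interval $I$, and let $0<\eps<1/2$. There is a finite list of dyadic $P_j\subset I$ and $\xi_j\in\R$ with
\[
\sum_j|W\cap P_j|\le16\eps^{-2}|W|\log(|I|/|W|)
\]
and the following property. Let $P\subset I$ be dyadic, $|P|\ge t_*$, and suppose that $P$ is contained in $d$ of the $P_j$. Put
\[
\operatorname{Span}(P)=\Big\{\sum_{P_j\supset P}n_j\xi_j:n_j\in\{0,\pm1\}\Big\}.
\]
If $|\widehat{\one_{W\cap P}}(\xi)|>\eps|W\cap P|$, then $\xi$ is within $4^d/(\eps|P|)$ of $\operatorname{Span}(P)$.
\end{lemma}

\begin{proof}
Start with $r=1$ on $I$, and go through the intervals $P$ with $|W\cap P|>0$ in order of decreasing length. Let $\mathbb E_W$ and $\mathbb E_r$ denote the means on $P$ with weights $\one_W$ and $r$.

Suppose that some $\phi=\cos(2\pi\xi x+\vartheta)$ satisfies $\mathbb E_W\phi-\mathbb E_r\phi>\eps/2$. Then add $(P,\xi)$ to the list, multiply $r$ on $P$ by $(1+\eps\phi/4)/\mathbb E_r(1+\eps\phi/4)$, and repeat. Each update preserves $\int r$ and increases $\int_W\log r$ by at least $\eps^2|W\cap P|/16$. By Jensen's inequality $\int_W\log r\le|W|\log(|I|/|W|)$, which gives the first claim.

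When we finish with $P$, the function $r$ on $P$ is proportional to a product of $d$ factors $1+\eps\phi/4$. This product is at least $2^{-d}$. It has frequencies in $\operatorname{Span}(P)$ and coefficients of total size at most $2^d$. A frequency $\xi$ as in the statement has $|\mathbb E_re(\xi x)|>\eps/2$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:inverse}(b)]
\textbf{Step 1: Cauchy--Schwarz.} Linearize $A^*$. For $x$ in a measurable set $X$, choose $I_x\in\cA$ containing $x$, an admissible $\tau(x)\in[|I_x|/2,|I_x|]$, and $|b(x)|\le1$. Put $\eps_1=\eps^2$, $\kappa_i=1-a_i/a_3$ and
\begin{gather*}
g_1^m=U(\cdot+\kappa_1m)\overline U,\qquad g_2^m=f_2(\cdot+\kappa_2m)\overline{f_2},\\
Y^m(x)=\sup_{\eps_1\tau(x)\le t\le\tau(x)}|A_t(g_1^m,g_2^m,1)(x)|.
\end{gather*}
Remove $f_3$ by the Cauchy--Schwarz inequality in $z=x+a_3y$. Expand the square as an integral over pairs $x,x+m$, where by symmetry $|I_x|\le|I_{x+m}|$. The inner integral runs over a subinterval of $[0,\tau(x)]$, so it is $O(\tau(x)(\eps_1+Y^m(x)))$. With $W_I=\{x:I_x=I\}$ we obtain
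\[
\Big|\int_XbA_\tau\Big|^2\lesssim\eps_1+\sum_{I\in\cA}\frac1{|I|}\int_{|m|\le C|I|}\int_{|I_x|\le|I|}\one_{W_I}(x+m)Y^m(x)\,dx\,dm.
\]
The intervals with $|W_I|<\eps_1|I|/K$ contribute $O(\eps_1)$. Fix one of the others and write $W=W_I$. We must bound its term by $C\eps_1|W|$. Since $Y^m\le1$, we may discard subsets of $W$ whose measure is $O(\eps_1|W|)$ on average in $m$. For the rest of the proof we replace $t_*$ by a power of two below $\eps_1t_*/4$.

\textbf{Step 2: few scales for each $m$.} Let $\cA^*$ consist of the dyadic $Q$ for which there is $x\in X$ with
\[
x\in Q\subset I_x,\qquad |Q|\ge\eps_1|I_x|/2,\qquad |I_x|\le|I|.
\]
Its height is $O(K\log(1/\eps_1))$. For $Q\in\cA^*$, admissibility shows that all leaves meeting $Q+a_1[0,|Q|]$ have length at most $|Q|$.

Apply Proposition \ref{p:step} with $k=2$ to $g_1^m,g_2^m$ and $\cA^*$, rescaled to each of the $O(1)$ dyadic intervals of length $|I|$ near $I$. Use the precision $\eps_1$ and $\eta=\eps_1^2/K$. We get a family $\cA^m$ of height at most $H=\ell^C$, and an exceptional set that we may discard.

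Let $\cB^m$ consist of the members of $\cA^*$ that belong to $\cA^m$, are maximal in $\cA^*$, or are maximal among those strictly inside some member of $\cA^m$. Its height is $O(H)$. For the remaining $x$,
\begin{equation}\label{e:Y}
Y^m(x)\lesssim\eps_1+\sum_{Q\in\cB^m}\sum_t\one_Q(x)|A_t(g_1^m,g_2^m,1)(x)|,
\end{equation}
where $t$ runs through a net of $O(1/\eps_1)$ points in $[|Q|/2,|Q|]$.

The members of $\cB^m$ together with their neighbors are $O(H)$-Carleson. Since $|W|\ge\eps_1|I|/K$, the John--Nirenberg lemma gives
\[
\sum_{Q\in\cB^m}|(W-m)\cap3Q|\lesssim H\log(K/\eps_1)|W|.
\]
Put $\eps_2=\eps_1^2/(H\log(K/\eps_1))$, and cover $Q+m$ by two dyadic intervals $P$ of length $|Q|$. By \eqref{e:Y}, it suffices to prove
\begin{equation}\label{e:goal}
\int_Q\one_{W\cap P}(x+m)|A_t(g_1^m,g_2^m,1)(x)|\,dx\lesssim\eps_2|W\cap P|
\end{equation}
for each $P$ that contains a point of $W$ which is not discarded.

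\textbf{Step 3: the relevant frequencies.} Apply Lemma \ref{l:chang} to $W$ with parameter $\eps_2^4/2$. Call $I$ and the $P_j$ \emph{centers}. The set $\operatorname{Span}(P)$ depends only on the smallest center $P_0$ containing $P$.

Discard the points lying in more than $d$ of the $P_j$, for a suitable integer $d\le\ell^C$. Discard also the centers in which $W$ has density below $\eps_1^2/K$. We may assume $\sum_{P_0}|W\cap P_0|\le d|W|$. Put $D=2\cdot4^d\eps_2^{-4}$, $\kappa=1-a_1/a_2$ and
\[
F=\kappa^{-1}\big(\operatorname{Span}(P)+[-D/|P|,D/|P|]\big).
\]

Write the left side of \eqref{e:goal} as $\int\beta A_t$ with $|\beta|\le\one_{W\cap P}(\cdot+m)$, and let $n_P=|W\cap P|$. Consider points $\zeta_1,\dots,\zeta_N$ at which $|\widehat\beta|>\eps_2^2n_P$, such that $|\widehat{\one_{W\cap P}}|\le\eps_2^4n_P/2$ at all their differences. The Cauchy--Schwarz inequality gives $(N\eps_2^2)^2\le N+N^2\eps_2^4/2$, so $N\le2\eps_2^{-4}$. Taking a maximal such set shows that $\{|\widehat\beta|>\eps_2^2n_P\}$ is covered by $2\eps_2^{-4}$ translates of $\kappa F$.

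Let $g$ be the restriction of $g_1^m$ to the leaves meeting $Q+a_1[0,|Q|]$. Restrict $g_2^m$ to $Q+a_2[0,|Q|]$. Convolve the averaging kernel with a normalized indicator of length $\eps_2t$. This costs $O(\eps_2n_P)$, and the Fourier transform of the new kernel has $L^1$ norm at most $1/(\eps_2t)$. Fourier inversion and the Cauchy--Schwarz inequality give
\begin{align}
\Big|\int\beta A_t\Big|&\lesssim\eps_2n_P+\eps_2^{-1}t^{-1/2}\sup_\zeta\|\widehat g(\xi)\widehat\beta(\zeta-\kappa\xi)\|_{L^2_\xi}\notag\\
&\lesssim n_P\Big(\eps_2+\eps_2^{-3}t^{-1/2}\sup_\theta\|\widehat g\|_{L^2(\theta+F)}\Big).\label{e:fourier}
\end{align}

\textbf{Step 4: localization to the leaves.} Take $1/\rho=\lceil(3^dd\,\eps_2^{-4})^2\rceil$. For a leaf $L$, let $\mu_L$ be the uniform probability density on
\[
\{h:|h|\le\rho|L|/D,\ \operatorname{dist}(\kappa^{-1}\xi_jh,\Z)\le\rho\text{ whenever }P_j\supset P_0\}.
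\]
By pigeonholing, this set has measure at least $\rho^{d+1}|L|/D$. Define
\[
\Xi(L,m)=\int(\mu_L*\mu_L)(h)\,\big|\av{(g_1^m\one_L)(\cdot+h)\,\overline{g_1^m}}_L\big|\,dh\le1.
\]
This depends on $P_0$, but not on $P$ or $Q$. We claim that
\begin{equation}\label{e:leaves}
\|\widehat g\|_{L^2(\theta+F)}\lesssim\eps_2^4t^{1/2}+\Big(\sum_L|L|\,\Xi(L,m)\Big)^{1/2},
\end{equation}
where the sum is over the leaves used to define $g$.

Let $\|\phi\|_2=1$, with $\widehat\phi$ supported in $F$. Then $\phi$ is a sum of at most $3^d$ terms $e(\kappa^{-1}\xi\,\cdot)\phi_\xi$, where $\xi\in\operatorname{Span}(P)$, $\|\phi_\xi\|_2\le1$, and $\phi_\xi$ has frequencies $O(D/t)$. For $h$ in the support of any of the $\mu_L$,
\[
|\phi(z+h)-\phi(z)|\lesssim d\rho\sum_\xi\cM\phi_\xi(z).
\]
The right side has $L^2$ norm $O(\eps_2^4)$. The points of the leaves within $\rho|L|$ of their endpoints have total measure $O(\rho t)$. So in the pairing of $\phi$ with $e(-\theta\,\cdot)g$, we may replace $\phi$ on each $L$ by $(\phi\one_L)*\mu_L$, with total error $O(\eps_2^4t^{1/2})$. Now \eqref{e:leaves} follows from
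\[
\|(e(-\theta\,\cdot)g\one_L)*\mu_L\|_2^2\le|L|\,\Xi(L,m).
\]

\textbf{Step 5: averaging in $m$.} With $w=\overline U\one_L$, the function averaged in $\Xi$ is
\[
U(z)w(z+h)\cdot U(z+h+\kappa_1m)\overline{U(z+\kappa_1m)}.
\]
Its average over $z\in L$ is a convolution as a function of $m$. By Plancherel's theorem, the mean of its modulus over any $m$-interval of length $|L|$ is at most
\[
C\sup_\theta|\av{Uw(\cdot+h)e(\theta\,\cdot)}_L|.
\]
Since $R\ge2D\rho^{-d-1}$, we may use \eqref{e:uniform} with $c=\mu_L*\mu_L$. Hence $\Xi(L,m)$ has mean $O(\delta)$ on each such $m$-interval.

Fix $P_0$, and let $\Omega_m$ be the union of the leaves with $\Xi(L,m)>\delta^{1/2}$. Call $P\subset P_0$ bad if the leaves in $\Omega_m\cap(CP-m)$ of length at most $|P|$ have total length above $\delta^{1/4}|P|$. If $P$ is not bad, then \eqref{e:fourier} and \eqref{e:leaves} give \eqref{e:goal}, provided $\delta^{1/4}\le\eps_2^8$. It remains to discard the bad intervals.

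Let $\cM_s$ be the maximal operator over intervals of length at least $s$. Let $L(z)$ be the leaf containing $z$. The Vitali covering lemma, applied to the intervals $CP$, bounds the measure of $W$ in the bad intervals by
\[
C\delta^{-1/4}\int_{\Omega_m\cap(CP_0-m)}\one_{\{|L(z)|\le|P_0|\}}\,\cM_{|L(z)|}\one_{W\cap P_0}(z+m)\,dz.
\]
For fixed $z$, the maximal function varies by at most a constant factor on $m$-intervals of length $|L(z)|$. On each of these, $z\in\Omega_m$ for a proportion $O(\delta^{1/2})$ of the $m$. So the mean over $|m|\le C|I|$ is at most
\[
C\delta^{1/4}\int_{CP_0}\cM\one_{W\cap P_0}\lesssim\delta^{1/4}|W\cap P_0|\log(K/\eps_1).
\]
The sum over $P_0$ is $O(\eps_1|W|)$ if $\delta\le\ell^{-C}$. This completes the proof.
\end{proof}

\section{Variation on few scales}

In this section we prove Proposition \ref{p:var}. Call a scheme \emph{deterministic} if $\cQ$ consists of all dyadic subintervals of $J$ with lengths in a given set. Define $\bD(K,\Gamma)$ like $\bR(K,\Gamma)$, using only deterministic schemes. By \eqref{e:trivial}, both constants are $O(1)$ for $K=1$.

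\subsection{Error terms}

\begin{lemma}\label{l:single}
Let $g_1,g_2,g_3$ be supported in $Q$ with $\av{|g_i|^2}_Q\le1$. Suppose that one of them is $\delta$-uniform for $\cD^\infty$ on each interval of a partition of $Q$, where $\delta\le1$. Then for $t\le|Q|$,
\[
\av{|A_t(g_1,g_2,g_3)|}_Q\lesssim\delta^{1/9}|Q|/t.
\]
\end{lemma}

\begin{proof}
Let $|Q|=1$, and say that $g_1$ is uniform. We bound
\[
\iint b(x)\prod_ig_i(x+a_iy)\,\one_{[0,t]}(y)\,dx\,dy,\qquad|b|\le\one_Q.
\]
Truncating $g_2,g_3$ at height $B$ costs $O(1/B)$, because the tails have $L^1$ norm at most $1/B$. Smoothing $\one_{[0,t]}$ at scale $B^{-3}$ also costs $O(1/B)$.

The smoothed kernel is a superposition of characters with total mass at most $B^{3/2}$. Each character can be absorbed into $b$ and $g_3$. Remove $g_3$ by the Cauchy--Schwarz inequality and use Plancherel's theorem. The square of the remaining integral is then at most
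\[
CB^4\int\big\|\big(g_1\,\overline{g_1}(\cdot+h)\big)^\wedge\big\|_\infty\,dh\lesssim B^4\delta,
\]
by \eqref{e:uniform} with $w=\overline{g_1}$. Take $B=\delta^{-1/9}$.
\end{proof}

\begin{lemma}\label{l:local}
Consider a scheme on $J$ of height at most $K$, with $M,n,\|f_i\|_\infty\le\Gamma$.
\begin{enumerate}
\item[(a)] Let $g\in L^2$ and $\mu>0$. Let $V'$ be the $\cV$ norm of $A_t$ over the active times with $m_tg>\mu$. Then
\[
\int_J\min(V'^2,\Gamma)\lesssim\bR(K,\Gamma)(\log\Gamma)\,\mu^{-2}\|g\|_2^2.
\]
\item[(b)] Let $V''$ be the $\cV$ norm over the times that belong to the scheme and satisfy $m_tf_2,m_tf_3\lesssim1$. Then
\[
\int_J\min(V''^2,\Gamma)\lesssim\bR(K,\Gamma^2)(\log\Gamma)^2\big(\|f_1\|_2^2+\Gamma^{-1}|J|\big).
\]
\end{enumerate}
The functions may be permuted. For deterministic schemes, $\bR$ may be replaced by $\bD$.
\end{lemma}

\begin{proof}
For (a), let $W$ run through the maximal dyadic subintervals of $J$ contained in $\{\cM(|g|^2)>\mu^2\}$. Their total length is $O(\mu^{-2}\|g\|_2^2)$. If $(x,t)$ belongs to $Q$ and $m_tg(x)>\mu$, then $x$ lies in some $W$ with $|W|\ge t$. The times with $Q\subset W$ are handled by the definition of $\bR$ on $W$. The others satisfy $t\le|W|\le2Mt$, and are handled by \eqref{e:pieces} and \eqref{e:trivial}.

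For (b), split the times into the $O(\log\Gamma)$ consecutive pieces
\[
m_tf_1\le\Gamma^{-1/2},\qquad \mu/2<m_tf_1\le\mu\quad(\mu=2^j\Gamma^{-1/2},\ j\ge1).
\]
On the first piece, apply the definition of $\bR$ to $\Gamma^{1/2}f_1$. On the others, apply (a) to $f_1/\mu$, with $g=f_1$ and threshold $\mu/2$.
\end{proof}

\subsection{One atom and two uniform functions}
Expanding a function into atoms will cost a factor $1/\delta$. The next lemma recovers exactly this factor, which is why we reach the sharp exponent.

\begin{lemma}\label{l:oneatom}
Let $U_1,U_2$ be supported in $Q$ and bounded by $\Gamma$, with $\av{|U_i|^2}_Q\lesssim1$. Suppose that they are $\delta$-uniform for $\cD^2$ on all dyadic intervals of length $s_0$, where $\delta\ge1/\Gamma$. Let $D$ be an atom of class $\cD^2$ for $Q$. Let $\Theta\subset[\Gamma^Cs_0,|Q|]$ have at most $\Gamma$ elements. Then
\[
\int\|A_t(U_1,U_2,D)(x)\|_{\cV(\Theta)}^2\,dx\lesssim\delta^2(\log\Gamma)^C|Q|.
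\]
\end{lemma}

\begin{proof}
For a kernel $k$ put
\[
B_k(x,u)=\int k(y)\,c(u-a_3y)\,e\big(\theta(u-a_3y)(x+a_3y)\big)\prod_{i=1}^2U_i(x+a_iy)\,dy.
\]
Let $k_t=t^{-1}\one_{[0,t]}$. By \eqref{e:shift}, $A_t(x)=\int w(x+u)B_{k_t}(x,u)\,du$. Since $\|w\|_2\|c\|_2\le1$, it suffices to show
\begin{equation}\label{e:Bgoal}
\iint\|B_{k_t}\|_{\cV(\Theta)}^2\,dx\,du\lesssim(\log\Gamma)^C\Pi,\qquad\Pi=\delta^2\|c\|_2^2|Q|.
\end{equation}
Put $v=y-u/a_3$. Take suitable multiples $p_i$ of $x+a_iu/a_3$, $i=1,2$, as new coordinates. Then
\begin{gather*}
B_k=\int F_1(p_1,v)F_2(p_2,v)\,k(v+p_1+p_2)\,dv,\\
F_i(p,v)=c_i(v)\,e(\theta_i(v)p)\,U_i(\lambda_ip+a_iv),
\end{gather*}
where $\lambda_1=-\lambda_2=a_1-a_2$, the $\theta_i$ are real, and $|c_i(v)|^2=|c(-a_3v)|$.

\textbf{An energy.} Let $\varphi_s(y)=s^{-1}e^{-\pi y^2/s^2}$. Let $\rho_i(\xi,v,v')$ be the Fourier transform in $p$ of $F_i(p,v)\overline{F_i(p,v')}$. Put
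\[
P(s,r)=\sum_i\iiint|\rho_i|^2e^{-2\pi s^2\xi^2}\varphi_r(v-v')\,d\xi\,dv\,dv',\qquad P(s)=P(s,s).
\]
Clearly $P(s,r)$ decreases in $s$. The $\xi$-integral equals
\[
\int\big|\big(F_i(\cdot,v)\overline{F_i(\cdot,v')}\big)*\varphi_s\big|^2\,dp,
\]
which is a positive semidefinite kernel in $(v,v')$. Since $\widehat{\varphi_r}$ decreases in $r$, so does $P(s,r)$.

For $s=s_0$, split the convolution over dyadic intervals $L$ of length $s_0$, and expand the Gaussian on each $L$ into characters. The last display is then at most
\[
C|c_i(v)c_i(v')|^2\sum_L|L|\sup_\theta\big|\av{U_i\,\overline{U_i}(\cdot+a_i(v'-v))\,e(\theta\,\cdot)}_L\big|^2.
\]
By \eqref{e:uniform}, for any interval $H$ of length $s_0$,
\[
\int_H\sup_\theta\big|\av{U_i\,\overline{U_i}(\cdot+h)\,e(\theta\,\cdot)}_L\big|^2dh\le\delta^2\int_{L+H}|U_i|^2.
\]
Integrating first in $v$ with $v'-v$ fixed, we get $P(s)\le P(s_0)\lesssim\Pi$ for $s\ge s_0$.

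\textbf{Differences of Gaussians.} Consider kernels $k=\varphi_r(\cdot-y_1)-\varphi_{r'}(\cdot-y_2)$, where $r\ge r'\ge Cs_0$ are powers of two, $|y_1-y_2|\le r$ and $|y_1|\lesssim\Gamma^3r$. We claim that
\begin{equation}\label{e:gauss}
\sum_j\|B_{k_j}\|_2^2\lesssim\Pi\log\Gamma
\end{equation}
for any $O(\Gamma)$ such kernels whose ranges $[r_j',2r_j]$ have bounded overlap. We may assume that the ranges are disjoint. Define
\[
\mathcal L[\Psi]=\iiint\rho_1\rho_2\,e\Big(-\xi\frac{v+v'}2\Big)\Psi(v-v',\xi)\,d\xi\,dv\,dv'.
\]
In the coordinates $p_1,p_2$ we have $\|B_k\|_2^2=\mathcal L[\Psi_k]$, where
\[
\Psi_k(d,\xi)=\int k(y+d/2)\overline{k(y-d/2)}\,e(\xi y)\,dy.
\]
Let $G_S(d,\xi)=e^{-\pi d^2/(2S^2)-\pi S^2\xi^2/2}$. Applying the identity to modulated Gaussians of width $S$ shows that
\begin{equation}\label{e:pos}
\mathcal L[g(d)G_S]\ge0\qquad\text{if }\widehat g\ge0.
\end{equation}

Take $S=\Gamma^5r$. For our kernels, $\Psi_k$ is a sum of four explicit Gaussians. Considering $|\xi|\le1/S$ and $|\xi|>1/S$ separately gives
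\begin{multline*}
|\Psi_k(d,\xi)-\Psi_k(d,0)G_S(d,\xi)|\\
\lesssim(\varphi_{Cr}+\varphi_{Cr'})(d)\Big(e^{-cr'^2\xi^2}-e^{-CS^2\xi^2}+\Gamma^{-1}e^{-cr'^2\xi^2}\Big).
\end{multline*}
By the two monotonicity properties of $P$, the value of $\mathcal L$ on a function with this bound is at most a constant times
\[
\operatorname{err}(r',r)=P(cr')-P(C\Gamma^5r)+\Gamma^{-1}\Pi.
\]
For the same reason, $\mathcal L[\varphi_sG_S]=q(s)+O(\operatorname{err}(r',r))$ for $s\in\{r',r,2r\}$, where
\[
q(s)=\mathcal L[\varphi_s(d)e^{-\pi s^2\xi^2}]=O(\Pi).
\]
The Fourier transform of $\Psi_k(\cdot,0)$ is $|\widehat k|^2\lesssim\widehat{\varphi_{r'}}-\widehat{\varphi_{2r}}$. So \eqref{e:pos} yields
\[
\|B_k\|_2^2\le C\operatorname{Re}\big(q(r')-q(2r)\big)+C'\operatorname{err}(r',r).
\]
It also yields $\operatorname{Re}(q(r')-q(r))\ge-C\operatorname{err}(r',r)$ for the intervals $[r',r]$ between consecutive ranges. Adding these inequalities makes the $q$-terms telescope. The errors sum to $O(\Pi\log\Gamma)$, because the intervals $[cr',C\Gamma^5r]$ have overlap $O(\log\Gamma)$. This proves \eqref{e:gauss}.

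\textbf{Sharp cutoffs.} Let $\Gamma'\approx\Gamma^3$ be a power of two. For $t\in\Theta\cap(T/2,T]$, with $T$ a power of two, replace $k_t$ by $k_t*\varphi_{T/\Gamma'}$. The error is acceptable in \eqref{e:Bgoal}, since $\|B_k\|_2\lesssim\|k\|_1\|c\|_2\Gamma|Q|^{1/2}$. After subtracting $B_{\varphi_T}$, the $\cV$ norm on $(T/2,T]$ is at most
\[
\frac CT\int_0^T|B_{\varphi_{T/\Gamma'}(\cdot-y)}-B_{\varphi_T}|\,dy.
\]
Connect these two Gaussians by one translation and $O(\log\Gamma)$ halvings of the width. For fixed $y/T$, apply \eqref{e:gauss} to each step, summing over $T$.

It remains to treat the sequence $B_{\varphi_T}$, which has at most $\Gamma$ terms. Its first term satisfies $\|B_{\varphi_T}\|_2^2\lesssim P(cT)\lesssim\Pi$. By the Rademacher--Menshov argument (see \cite{LL}), its $2$-variation is bounded by $O(\log\Gamma)$ square functions of consecutive increments. Each of these is covered by \eqref{e:gauss}.
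\end{proof}

\subsection{Two recursions}
We prove, for integers $2\le\nu\le\Gamma$ and $K\le\Gamma$,
\begin{align}
\bD(K,\Gamma)&\lesssim(\log\Gamma)^C\big(\nu+\bD(\lceil K/\nu\rceil,\Gamma^C)\big),\label{e:recD}\\
\bR(K,\Gamma)&\lesssim(\log\Gamma)^C\big(\nu^4\,\bD(\Gamma^C,\Gamma^C)+\bR(\lceil K/\nu\rceil,\Gamma^C)\big).\label{e:recR}
\end{align}
Take $\nu=\lceil\Gamma^{1/d}\rceil$ and iterate $d$ times, with $d$ large. The first recursion gives $\bD(\Gamma,\Gamma)\lesssim_\eps\Gamma^\eps$ for every $\eps>0$. The second then gives Proposition \ref{p:var}.

In both proofs we may assume that the $f_i$ are supported in $J$. We may also assume that there is an active pair, so that $\|f_i\|_2^2\lesssim|J|$.

Split the generations of $\cQ$ into at most $\nu$ consecutive blocks, each of height at most $\lceil K/\nu\rceil$. By \eqref{e:pieces}, we can estimate the blocks separately and add the results. The maximal intervals of a block are its tops. We use Lemma \ref{l:reg} with $T=\infty$.

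\begin{proof}[Proof of \eqref{e:recD}]
Use the class $\cD^2$. Let $\delta$ run through the powers of two from about $\Gamma$ down to $\delta_0\approx\Gamma^{-C}$. For a given block, let the leaves be all dyadic intervals whose length is $\Gamma^{-C'}$ times the smallest length in the block, with $C'$ large. Write
\[
f_i=S_i^\delta+U_i^\delta+e_i^\delta,
\]
where $S_i^\delta=S_Q$ on each top $Q$ and $U_i^\delta=U_L$ on each leaf $L$. All these functions are bounded by $\Gamma^C$, with an exponent independent of $C'$. At the largest level, $U_i^\delta=f_i$ and $S_i^\delta=e_i^\delta=0$.

Each scale lies between the tops and the leaves of $O(\log\Gamma)$ blocks. So Lemma \ref{l:reg} and \eqref{e:energy} give
\begin{equation}\label{e:esum}
\sum_{\text{blocks}}\|e_i^\delta\|_2^2\lesssim|J|\log\Gamma.
\end{equation}
At active pairs we have $m_tU_i^\delta\lesssim1$, since the residual has smaller $L^2$ norm than $f_i$ on each leaf.

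Telescope over $\delta$, changing one function at a time. Then $A_t(f_1,f_2,f_3)$ equals $A_t(U_1^{\delta_0},U_2^{\delta_0},U_3^{\delta_0})$ plus $O(\log\Gamma)$ further terms. Each of them has one entry
\[
(S_i^\delta-S_i^{2\delta})+(e_i^\delta-e_i^{2\delta})
\]
and two entries of the form $U_j^\delta$ or $U_j^{2\delta}$.

The first term is negligible by Lemma \ref{l:single}, applied on each member of $\cQ$ that has an active pair. Here we use that there are at most $\Gamma^2$ times and that $\min(V^2,\Gamma)\le\Gamma^{1/2}V$.

By Lemma \ref{l:local}(b) and \eqref{e:esum}, the terms containing some $e_i$ contribute in total
\[
O\big((\log\Gamma)^C\bD(\lceil K/\nu\rceil,\Gamma^C)|J|\big).
\]

Finally, on a top $Q$ with an active pair we have $\av{|f_i|^2}_Q\lesssim1$, and hence $\|S_i^\delta-S_i^{2\delta}\|_Q\lesssim1/\delta$. Apply convexity and Lemma \ref{l:oneatom}, with $\Gamma^C$ in place of $\Gamma$. The corresponding term contributes
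\[
O\big(\delta^{-2}\cdot\delta^2(\log\Gamma)^C|Q|\big).
\]
Summing over levels, tops and blocks proves \eqref{e:recD}.
\end{proof}

\begin{proof}[Proof of \eqref{e:recR}]
Use the class $\cD^\infty$ and a single level $\delta=\Gamma^{-C}$. The leaves of a block are the tops of the next block, completed to a partition of the current tops by intervals shorter than all members of $\cQ$. On the union of the tops write $f_i=S_i+U_i+e_i$ as before. Then
\[
\sum_{\text{blocks}}\|e_i\|_2^2\lesssim|J|,\qquad\|S_i\|_2^2\lesssim|J|\text{ in each block}.
\]
Put $g^2=\sum_i(|e_i|^2+\nu^{-1}|S_i|^2)$. By Lemma \ref{l:local}(a), the active times with $m_tg>1$ contribute in total $O(\bR(\lceil K/\nu\rceil,\Gamma)(\log\Gamma)|J|)$.

At the other active times we have $m_te_i\le1$ and $m_tS_i\le\nu^{1/2}$. Expand $A_t(S_1,S_2,S_3)$ using $S_i=f_i-U_i-e_i$. One term is $A_t(f_1,f_2,f_3)$. The terms containing some $U_i$ are negligible by Lemma \ref{l:single}, because each member of the block is a union of leaves. The remaining terms contain some $e_i$, and Lemma \ref{l:local}(b) handles them. It remains to estimate $A_t(S_1,S_2,S_3)$ on each top $Q$.

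We have $\|S_i\|_Q\le\Gamma^C$. Apply Lemma \ref{l:atoms} with precision $\Gamma^{-C}$ and $\eta=1/\Gamma$. This gives a set $\Sigma$ of at most $\Gamma^C$ scales. Choose a power of two $M'\approx\Gamma(1+\#\Sigma)$, and add to $\Sigma$ all scales between $|Q|/M'$ and $|Q|$. Discard the exceptional set. Discard also those $x$ for which some $I(x,\sigma)$, with $\sigma\in\Sigma$ and $\sigma\le|Q|/M'$, is not contained in a dyadic subinterval of $Q$ of length $M'\sigma/2$. The discarded set has measure $O(|Q|/\Gamma)$, so it contributes $O(|Q|)$.

Now move each time $t$ up to the next point of $\bigcup_{\sigma\in\Sigma}[\sigma/2,\sigma]$. This preserves the order of the times and the bound $m_tS_i\le\nu^{1/2}$. It changes the $\cV$ norm by $O(1)$. The resulting times above $|Q|/M'$ are handled by \eqref{e:trivial}. The others are active for the functions $\nu^{-1/2}S_i\one_Q$ in a deterministic scheme with ratio $M'$ and height at most $\Gamma^C$. So the top contributes
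\[
O\big(\nu^3(\log\Gamma)\bD(\Gamma^C,\Gamma^C)|Q|\big).
\]
Summing over the tops of all $\nu$ blocks proves \eqref{e:recR}.
\end{proof}

\section{Sharp variation bounds for ergodic averages}

\begin{proof}[Proof of Theorem \ref{t:ergodic}]
Replacing $T$ by a power, we may assume $\gcd(a_1,a_2,a_3)=1$. Let $f^*(x)$ be the supremum of the averages of $|f(T^nx)|^2$ over all intervals of integers containing $0$. We claim that if $B\ge1$ and $|f_i|\le B$, then
\begin{equation}\label{e:transfer}
\big\|\,\|M_N\|_{V^r_N(\N)}\big\|_{L^2(\{f_1^*,f_2^*,f_3^*\le1\})}\lesssim_{r,\eps}B^\eps.
\end{equation}
The case $B=1$ is the first assertion of the theorem.

Fix $x$ and a small $\rho>0$ depending on the $a_i$. Put $F_i(z)=f_i(T^kx)$ for $|z-k|\le\rho$, $k\in\Z$, and $F_i=0$ elsewhere. Let $z=k+u$ with $|u|\le\rho/2$. Then $\cM(|F_i|^2)(z)\lesssim f_i^*(T^kx)$.

By B\'ezout's identity, $\prod_iF_i(z+a_iy)$ vanishes unless $y$ is within $C\rho$ of an integer $n$. Near $n$ it equals $\prod_if_i(T^{k+a_in}x)$ on a set of length $b(u)\approx\rho$, and vanishes otherwise. Hence
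\[
(N-\tfrac12)A_{N-1/2}(F_1,F_2,F_3)(z)=b(u)\,NM_N(T^kx)-b'(u)\prod_if_i(T^kx)
\]
with $0\le b'(u)\le b(u)$. It follows that, if all $f_i^*(T^kx)\le1$,
\[
\|M_N(T^kx)\|_{V^r(1\le N\le L)}\lesssim1+\|A_t(F_1,F_2,F_3)(z)\|_{V^r((0,L])}.
\]
Apply \eqref{e:var}, rescaled to $[0,L)$. Integrate in $x$, use the invariance of $\mu$, and let $L\to\infty$. This gives \eqref{e:transfer}.

Now let $f_i\in L^p$ with $p>2$. Split $f_i=\sum_{k\ge0}f_{i,k}$, where $f_{i,0}$ is the part with $|f_i|\le1$ and, for $k\ge1$, $f_{i,k}$ is the part with $2^{k-1}<|f_i|\le2^k$. Put $\sigma_k=2^{-k(p-2)/4}$. Then $\|f_{i,k}\|_2^2\le C_f\sigma_k^4$.

By the maximal ergodic theorem, the sets
\[
X_\Lambda=\{x:f_{i,k}^*(x)\le\Lambda^2\sigma_k^2\text{ for all }i,k\}
\]
exhaust $X$ up to a null set as $\Lambda\to\infty$. Apply \eqref{e:transfer} to the functions $f_{i,k_i}/(\Lambda\sigma_{k_i})$, and sum over $k_1,k_2,k_3$. The $L^2(X_\Lambda)$ norm of the $r$-variation is at most a constant times
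\[
\Lambda^3\Big(\sum_{k\ge0}\sigma_k\,(2^k/\sigma_k)^\eps\Big)^3,
\]
which is finite for small $\eps$. So the $r$-variation is finite almost everywhere.
\end{proof}

\end{document}
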